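# Graphs with an excluded minor have polynomial Weisfeiler–Leman dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grohe proved that the Weisfeiler–Leman dimension of $K_h$-minor-free graphs is bounded by some function of $h$. We prove that it is bounded by a polynomial in $h$. This follows from a new separator theorem: in every $K_h$-minor-free graph one can individualize $h^{O(1)}$ vertices so that, after color refinement, the vertices with a unique color form a balanced separator. The proof uses the grid theorem and the flat wall theorem. It uses neither the graph minor structure theorem nor definable decompositions.

## 1. Introduction

The *Weisfeiler–Leman (WL) dimension* of a graph is the least $k$ such that the $k$-dimensional WL algorithm distinguishes it from every non-isomorphic graph. Equivalently, $k+1$ variables suffice to define the graph in first-order logic with counting [1, 12]. A central problem is to bound this dimension in terms of the structure of the graph.

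**Previous results.** The maximum dimension of an $n$-vertex graph is $\Theta(n)$ [1]. Kiefer and Neuen [15] proved the upper bound $n/4+o(n)$ by repeatedly individualizing vertices, refining, and splitting into components. Schneider and Schweitzer [19] obtained $0.15n+o(n)$. The dimension is at most $k$ for treewidth $k$ [14] and at most $4g+3$ for Euler genus $g$ [8]. For planar graphs it is at most $3$ [16], recently improved to $2$ [6].

The general theorem behind the last three bounds is due to Grohe [7]: the dimension of $K_h$-minor-free graphs is bounded by a function of $h$. Its proof develops a definable version of the Robertson–Seymour structure theory, and the resulting bounds are enormous (see the discussion in [6]). To my knowledge no polynomial bound was known. The $n^{\operatorname{polylog}h}$ isomorphism test of Grohe, Neuen and Wiebking [9] is group-theoretic and does not bound the dimension.

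**New results.** Throughout, $h\ge 3$.

**Theorem 1.** *There is an absolute constant $c$ such that every vertex-colored $K_h$-minor-free graph has WL dimension at most $h^c$.*

For $Y\subseteq V(G)$, let $\operatorname{cl}(Y)$ be the set of vertices that have a unique color after individualizing $Y$ and running color refinement.

**Theorem 2.** *There is a polynomially bounded function $p=p(h)$ with the following property. Let $G$ be a vertex-colored $K_h$-minor-free graph with nonnegative vertex weights of total $1$. Then there is a set $Y$ of at most $p$ vertices such that every component of $G-\operatorname{cl}(Y)$ has weight at most $1/2$.*

A balanced separator may need $\Omega(\sqrt n)$ vertices. Theorem 2 says that a bounded number of choices always suffices to give each vertex of some balanced separator its own name.

**Corollary 3.**

1. *An $n$-vertex $K_h$-minor-free graph has $1$-WL depth, in the sense of [15], at most $p(h)\log_2 n$.*
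2. *If $K_h$ is the largest complete graph in a minor-closed class, then the WL dimension of the class is between $\Omega(h)$ and $h^{O(1)}$.*
3. *A $K_h$-minor-free graph is determined by its homomorphism counts from graphs of treewidth at most $h^c$.*

*Proof.* For (1), apply Theorem 2 with uniform weights. Individualize $Y$, refine, flip away all edges at singleton color classes, and recurse on the components. For (2), the class excludes $K_{h+1}$ and contains all $h$-vertex graphs, so Theorem 1 and [1] apply. Part (3) follows from Theorem 1 and [4]. ∎

The exponent in Theorem 1 must be at least $2$. Indeed, the bounded-degree graphs of [1] with fewer than $\binom h2$ edges have no $K_h$ minor and reach dimension $\Omega(h^2)$. So the maximum dimension is $h^{\Theta(1)}$. Our exponent is very large, because the grid theorem is applied several times in succession.

**Idea of the proof.** A region in which no vertex has a unique color should behave like two or more parallel sheets, so paths can cross in it. Two sheets alone are harmless, as a sphere with a reflection shows. If a third, grid-like sheet is attached, we get a large clique minor (Proposition 12). The main difficulty is that refinement might collapse a highly connected region to a narrow quotient, in which no sheets are visible. Proposition 13 excludes this when a third sheet is present. Section 6 creates the third sheet by individualizing few vertices.

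The individualize–refine–split scheme is taken from [15]. Extracting minors from stable colorings is an idea of [9], and the rigidity of $3$-connected planar graphs under individualization [16] is a precursor of Theorem 2. The halving step in Section 3 comes from treewidth approximation [18].

## 2. Equitable partitions

Graphs are finite and simple. A vertex set is *connected* if it induces a connected subgraph.

A partition $\pi$ of $V(G)$ is *equitable* if, for all cells $y,y'$ (possibly equal), all vertices of $y$ have equally many neighbors in $y'$. The *quotient* $G/\pi$ has the cells as vertices, and two distinct cells are adjacent if an edge joins them. A vertex is *fixed* if it forms a cell, and we identify it with that cell. A set is *invariant* if it is a union of cells.

Equitability is preserved by restricting to an invariant set. It is also preserved by contracting a connected invariant set to a new fixed vertex.

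For a colored graph, let $\pi_Y$ be the coarsest equitable partition that refines the coloring and fixes every vertex of $Y$. Color refinement computes $\pi_Y$, and $\operatorname{cl}(Y)$ is its set of fixed vertices. If $Y\subseteq Y'$, then $\pi_{Y'}$ refines $\pi_Y$.

Let $y_0,\dots,y_k$ be the sequence of cells along a path of $G$ or of $G/\pi$. A *lift* is a walk $v_0,\dots,v_k$ in $G$ with $v_i\in y_i$. Every lift of a consecutive subsequence extends to a lift of the whole sequence. The *random lift* starts at a uniform vertex of $y_0$ and always moves to a uniform neighbor in the next cell. By equitability, each $v_i$ is uniform in $y_i$. Consequently:

> **(R)** The random lifts of a family of disjoint paths of $G$ together visit each vertex at most once in expectation.

**Lemma 4.**

(a) *If a connected set of cells contains a fixed vertex, its union is connected in $G$. Hence, if $U$ is invariant, every component of $G[U]$ that contains a fixed vertex is invariant.*

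(b) *A path of $G/\pi$ without fixed vertices has two disjoint lifts.*

*Proof.* (a) Every vertex of the union starts a lift that ends at the fixed vertex. For the second statement, apply this to the cells meeting the component.

(b) The random lift contains any given vertex with probability at most $1/2$, so no single vertex meets all lifts. Apply Menger's theorem to the digraph formed by the lifts. ∎

**Lemma 5.** *Let $S$ be a set of fixed vertices and let $U$ be invariant. If there are $|S|$ disjoint $S$–$U$ paths, they can be chosen so that, for some linear order of the cells, the cells strictly increase along each path.*

*Proof.* Choose the paths with minimum total length. Let $f(y,y')$ count their steps from cell $y$ to cell $y'$. Suppose the support of $f$ contains a directed cycle or loop. Subtract $1$ along it, and spread each remaining value $f(y,y')$ evenly over the ordered pairs of adjacent vertices in $y\times y'$. By equitability, this is a fractional $S$–$U$ flow of value $|S|$ that respects unit vertex capacities and has smaller total length. This contradicts the integrality of minimum-cost flows. So the support is acyclic, and we take a topological order. ∎

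**Lemma 6.** *Let $G$ be $K_h$-minor-free. Suppose $k\ge h$ disjoint paths start at fixed vertices and meet a cell $z$ exactly in their last vertices. Then some cell $z'\ne z$ meets at least $k/h$ of them.*

*Proof.* We have $|z|\ge h$. Suppose $G/\pi$ has $h$ paths from the starting vertices to $z$ that are disjoint except for $z$. By Lemma 4(a), they give $h$ disjoint connected sets, each adjacent to every vertex of $z$. This yields a $K_{h,h}$ minor and hence a $K_h$ minor. By Menger's theorem, fewer than $h$ cells other than $z$ therefore meet all the given paths. ∎

## 3. Theorem 2 implies Theorem 1

**Lemma 7.** *Let $Y\subseteq X$ and let $E$ be a component of $G-\operatorname{cl}(Y)$. Then $\pi_X|_E$ depends only on $Y$ and $X\cap E$. If $E$ meets $\operatorname{cl}(X)$, then $E$ is $\pi_X$-invariant.*

*Proof.* Let $\sigma_E$ be the coarsest equitable partition of $G[E]$ that refines $\pi_Y|_E$ and fixes $X\cap E$. The partition $\pi_X|_E$ has these properties, so it refines $\sigma_E$. Conversely, the partitions $\sigma_{E'}$ of all components $E'$, together with the singletons of $\operatorname{cl}(Y)$, form an equitable partition of $G$ that fixes $X$. It refines $\pi_X$. Hence $\pi_X|_E=\sigma_E$. The last statement is Lemma 4(a). ∎

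Write $\equiv$ for equivalence in counting logic with $3p+7$ variables. For a tuple $\bar x$, let $\chi_{\bar x}$ be the stable coloring after individualizing its entries in order, with color names shared between graphs. We use two standard facts [10, 12].

- If $(G,\bar x)\equiv(H,\bar y)$ and $|\bar x|<3p+7$, there is a bijection $f$ such that $(G,\bar xu)\equiv(H,\bar yf(u))$ for all $u$.
- Each color of $\chi_{\bar x}$ is definable with two variables besides $\bar x$. Hence so is $\operatorname{cl}(\bar x)$. The component of $v$ in $G-\operatorname{cl}(\bar x)$ is then definable with two variables besides $\bar xv$.

Let $G$ be $K_h$-minor-free and let $H$ be arbitrary.

**Claim.** *Suppose $|\bar x|\le 2p+2$, $v\notin\operatorname{cl}(\bar x)$ and $(G,\bar xv)\equiv(H,\bar yw)$. Let $C$ and $D$ be the components of $v$ in $G-\operatorname{cl}(\bar x)$ and of $w$ in $H-\operatorname{cl}(\bar y)$. Then some isomorphism $G[C]\to H[D]$ takes $\chi_{\bar x}$ to $\chi_{\bar y}$.*

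*Proof.* We use induction on $|C|$. Apply Theorem 2 with uniform weights on the vertices of $\bar xv$. We get a tuple $\bar z$ of length at most $p$ such that each component of $G-\operatorname{cl}(\bar z)$ contains at most $p+1$ of those vertices.

Put $\bar x'=\bar xv\bar z$, which has length at most $3p+3$. Extend $\bar yw$ to an equivalent tuple $\bar y'$, and take a bijection $f$ for $\bar x',\bar y'$ as above. It preserves the new colors and maps $C$ onto $D$.

Let $u\in C\setminus\operatorname{cl}(\bar x')$. Let $C_u$ be its component in $G-\operatorname{cl}(\bar x')$, and let $D_u$ be the component of $f(u)$ in $H-\operatorname{cl}(\bar y')$. Then $C_u\subseteq C\setminus\{v\}$. Let $E$ be the component of $G-\operatorname{cl}(\bar z)$ containing $C_u$. Define $\bar x''$ as follows.

- If $E$ avoids $\operatorname{cl}(\bar x')$, let $\bar x''=\bar z$.
- Otherwise let $\bar x''$ list $\bar z$, the vertices of $\bar xv$ in $E$, and one vertex $e\in E\cap\operatorname{cl}(\bar x')$.

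Then $|\bar x''|\le 2p+2$. Adding $e$ to $\bar x'$ does not change its partition. So, by Lemma 7, $\bar x'$ and $\bar x''$ induce the same partition of $E$ and fix the same vertices of $E$. Thus $C_u$ is also a component of $G-\operatorname{cl}(\bar x'')$, and on $C_u$ each $\chi_{\bar x''}$-color determines a $\chi_{\bar x'}$-color.

These facts, including the correspondence of colors, are expressible with two variables besides $\bar x'ue$. They therefore hold for the corresponding tuple in $H$. By induction, some isomorphism $G[C_u]\to H[D_u]$ takes $\chi_{\bar x'}$ to $\chi_{\bar y'}$.

Since $f$ is a bijection, the components of each colored isomorphism type cover equally many vertices of $C\setminus\operatorname{cl}(\bar x')$ and $D\setminus\operatorname{cl}(\bar y')$. So the components can be matched isomorphically. Map the fixed vertices according to their colors. Stable colors determine adjacency to fixed vertices, so the combined map is the required isomorphism. ∎

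If $G\equiv H$, apply the Claim with $\bar x$ empty to each component of $G-\operatorname{cl}(\emptyset)$, and combine the isomorphisms in the same way. This gives $G\cong H$. So $G$ has WL dimension at most $3p+6$.

The rest of the paper proves Theorem 2.

## 4. Linked sets, grids and walls

### Linked sets

A *separation* of $G$ is a pair $(V_1,V_2)$ with union $V(G)$ and no edge between $V_1\setminus V_2$ and $V_2\setminus V_1$. Its *order* is $|V_1\cap V_2|$. Call a set $T$ *$c$-linked* if every separation satisfies
$$\min(|T\cap V_1|,|T\cap V_2|)\le c\,|V_1\cap V_2|.$$
This property passes to subsets of $T$ and to supergraphs of $G$. By Menger's theorem, $T$ is $1$-linked exactly when any two of its subsets of equal size $j$ are joined by $j$ disjoint paths.

**Lemma 8.**

(a) *If $T'$ is joined to a $c$-linked set by $|T'|$ disjoint paths, then $T'$ is $(c+1)$-linked.*

(b) *If a set $T$ of fixed vertices is joined to one cell $z$ of an equitable partition by $|T|$ disjoint paths, then $T$ is $2$-linked.*

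*Proof.* Consider a separation $(V_1,V_2)$ of order $j$. In (a), all but at most $j$ of the paths starting in $V_i$ end in $V_i$, which gives the bound. In (b), assume that $V_2$ contains at least half of $z$. The random lift of each path starting in $T\cap V_1$ meets $V_1\cap V_2$ with probability at least $1/2$. By (R), $|T\cap V_1|\le 2j$. ∎

In a graph with nonnegative weights of total at most $1$, call a set *heavy* if its weight exceeds $1/2$. Any two heavy sets intersect. The next lemma is a variant of a standard argument from proofs of the grid theorem (compare [5]).

**Lemma 9.** *Let $H$ be such a weighted graph and let $C,T\subseteq V(H)$. Suppose that, for every $Z$ with $|Z|\le 2k$, the graph $H[C]-Z$ has a heavy component $\beta(Z)$, and $H-Z$ contains a path from $T$ to $\beta(Z)$. Then there are $X\subseteq B\subseteq C$ with $|X|=k$ such that:*

(i) *there are $k$ disjoint paths from $T$ to $X$ that meet $B$ only in their last vertices;*

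(ii) *if $|Z|\le k$, then $H[B]-Z$ has a heavy component containing all but at most $|Z|$ vertices of $X$.*

*In particular, $X$ is $1$-linked in $H[B]$.*

*Proof.* Call $(B,X)$ *admissible* if $X\subseteq B\subseteq C$, $|X|\le k$, $\beta(X)\subseteq B$, no edge joins $B\setminus X$ to $C\setminus B$, and there are $|X|$ paths as in (i). The pair $(C,\emptyset)$ is admissible. Choose an admissible pair with $|B|$ minimum and then $|X|$ maximum.

No set $Z$ of size $|X|$ meets all $T$–$B$ paths, since $\beta(Z)$ meets $\beta(X)\subseteq B$. The augmenting form of Menger's theorem gives disjoint $T$–$B$ paths with end set $X\cup\{v\}$ for some $v\in B\setminus X$. Maximality forces $|X|=k$.

Suppose (ii) fails for $Z$. Put $\beta_0=\beta(X\cup Z)\subseteq B$, and let $\beta_1$ be the component of $H[B]-Z$ containing it. Then $Z\cup(X\cap\beta_1)$ has size less than $k$ and meets all $X$–$\beta_0$ paths in $H[B]$. Let $X'$ be a minimum set meeting all these paths. Let $B'$ consist of $X'$ and the vertices of $B$ not reachable from $X$ in $H[B]-X'$.

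Then $\beta_0\subseteq B'$, and no edge joins $B'\setminus X'$ to $C\setminus B'$. As $\beta(X')$ meets $\beta_0$, it lies in $B'$. Menger's theorem gives $|X'|$ disjoint paths in $H[B]$ from $X$ to $X'$ that meet $B'$ only in their last vertices. They extend paths from (i), so $(B',X')$ is admissible. But $B'$ misses the nonempty set $X\setminus X'$, contradicting minimality. ∎

### Grids

A *grid model* consists of disjoint connected *branch sets* $B_{ij}$ such that branch sets at neighboring grid positions are joined by an edge. It is *$T$-rooted* if every branch set of the top row meets $T$. We use the following rooted form of the polynomial grid theorem [2, 3].

**Theorem A** ([11, Theorem 9], building on [17]). *There is a polynomial $g$, with $g(r)\ge r$, such that for every graph $H$ and every $T\subseteq V(H)$ one of the following holds:*

- *$H$ has a $T$-rooted $r\times r$ grid model;*
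- *$H$ has a separation $(V_1,V_2)$ of order at most $g(r)$ with $|T\cap V_1|,|T\cap V_2|\ge|T|/3$.*

In [11], the second outcome is a tree decomposition of polynomial width of an induced subgraph containing $T$, such that each remaining component has its neighborhood in one bag. A central bag gives the stated separation in the usual way.

In particular, **a $c$-linked set of size greater than $3c\,g(r)$ roots an $r\times r$ grid model.**

### Walls

An *$n$-wall* is a subdivision of the hexagonal grid obtained from the grid with $n$ rows and $2n$ columns by deleting alternate vertical edges and then the two vertices of degree one. It has $n$ disjoint rows and $n$ disjoint zigzag columns, and we regard it as drawn in the plane. Every $n\times 2n$ grid model contains an $n$-wall whose $i$th row runs through grid row $i$ and whose $j$th column runs through grid columns $2j-1$ and $2j$.

Put $\alpha=12288h^{24}$.

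**Theorem B** (flat wall theorem [18]; this version is [13, Theorem 1.5]). *Let $G$ be $K_h$-minor-free and let $W$ be a wall in $G$ of size $49152h^{24}(40h^2+r)$. Then there are a set $A$ with $|A|\le\alpha$ and an $r$-subwall $W^*$ of $W$ that avoids $A$ and is flat in $G-A$.*

We need only one consequence of flatness. Let $D$ be the outer cycle of $W^*$. The *compass* is the subgraph induced by $D$ and the component of $G-A-D$ containing the interior of $W^*$. The corners $\mathrm{nw},\mathrm{ne},\mathrm{se},\mathrm{sw}$ can be chosen so that the compass has no *cross*, meaning no two disjoint paths joining $\mathrm{nw}$ to $\mathrm{se}$ and $\mathrm{ne}$ to $\mathrm{sw}$. The corners divide $D$ into four *sides*.

**Lemma 10.** *There is a function $\omega(r)\ge r$, polynomial in $h$ and $r$, with the following property. For every $\omega(r)$-wall $W$ in a $K_h$-minor-free graph, there are $A$ and $D$ as above, and $r$ consecutive rows and $r$ consecutive columns of $W$ that avoid $A$. Their parts inside $D$ lie in the compass and avoid the corners. The rows join the left side to the right side, and the columns join the top side to the bottom side.*

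*Proof.* Take $W^*$ of size $(\alpha+1)(r+1)+6$. Among the rows of $W$ strictly between the third and the third-last row of $W^*$, at most $\alpha$ meet $A$. So $r$ consecutive ones avoid $A$. Choose columns in the same way. Their parts inside $D$ meet the interior of $W^*$, so they lie in the compass. ∎

Let $W'$ be the union of $D$ and these parts. Any two of the $r$ rows and two of the $r$ columns contain a unique cycle, which we call a *box*. For a box $O$, let $K(O)$ be the union of the components of $G-A-O$ that contain a vertex of $W'$ strictly inside $O$.

**Lemma 11.** *$K(O)$ contains no vertex of $W'$ outside $O$. Consequently, $K(O)$ lies in the compass. Boxes bounding disjoint closed discs have disjoint sets $K(O)$, and nested boxes have nested sets $K(O)$.*

*Proof.* Otherwise $G-A$ has a path $P$ from a vertex $u\in W'$ inside $O$ to a vertex $v\in W'$ outside $O$, with no inner vertex in $W'$.

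Starting at the top left corner of $O$, follow its top side rightwards and its left side downwards, continuing until $D$ is reached. The resulting path cuts off a closed quadrant containing $O$. The disc of $O$ is the intersection of the four quadrants obtained from its four corners. By symmetry, we may assume that $v$ is outside the first quadrant. If $v\in D$, we may also assume that it lies on the top or left side and is not $\mathrm{ne}$ or $\mathrm{sw}$.

Extend the path bounding the quadrant along $D$, up to $\mathrm{ne}$ and left to $\mathrm{sw}$. Avoiding this path, $u$ reaches $\mathrm{se}$ by going right or down in $W'$, and $v$ reaches $\mathrm{nw}$ by going left or up. Together with $P$, this is a cross. ∎

## 5. Frames

A *frame* in a $K_h$-minor-free graph $G$ consists of:

- a set $R\subseteq V(G)$ and an equitable partition $\pi$ of $G[R]$;
- distinct fixed vertices $t_1,\dots,t_k\in R$, called *terminals*;
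- a $k\times k$ grid model in $G-R$, the *outer grid*, whose $j$th top branch set is adjacent to $t_j$.

The *quotient* of the frame is $Q=G[R]/\pi$. Any subsequence of the terminals again gives a frame, by merging columns of the outer grid. The outer grid is the third sheet mentioned in the introduction.

**Proposition 12.** *Let $d=h^6$. The quotient of a frame cannot contain a $d\times d$ grid model without fixed vertices, together with $d$ disjoint paths from terminals to the $d$ distinct top branch sets that meet the model only in their last cells.*

*Proof.* Suppose it does. By the Erdős–Szekeres theorem, $h^3$ of the paths reach the top row in the order of their terminals or in the reverse order. Take $\binom h2$ consecutive groups of $2h$ of these terminals.

Within each group, join the first $h$ terminals to the last $h$ by nested disjoint paths $P_1,\dots,P_h$ of $Q$, with $P_i$ running along row $i$ of the model. Different groups use disjoint sets of columns. Join the last $h$ terminals of each group to the first $h$ of the next by nested paths in the outer grid. This gives $h$ disjoint tracks through all the groups. By Lemma 4(a), each $P_i$ corresponds to a connected set in $G$.

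Within one group we can exchange any two neighboring tracks. The paths $P_i$ and $P_{i+1}$ run through two adjacent branch sets. Within these, take a shortest path from a cell $y\in P_i$ to a cell $y'\in P_{i+1}$. By Lemma 4(b), it has disjoint lifts $M_1,M_2$. Each half of $P_i-y$ contains a terminal, so its union is connected, and this union is adjacent to every vertex of $y$. The same holds for $P_{i+1}-y'$.

Join the first half of $P_i$ to the second half of $P_{i+1}$ through $M_1$. Join the first half of $P_{i+1}$ to the second half of $P_i$ through $M_2$. The two resulting sets are connected, disjoint and adjacent.

Now reverse the order of the tracks by $\binom h2$ exchanges of neighbors, one in each group. Every pair is exchanged once. We obtain $h$ disjoint, pairwise adjacent connected sets, which is a contradiction. ∎

**Proposition 13.** *There is $q\le h^{O(1)}$ such that in no frame are $q$ terminals joined to a single cell by disjoint paths of $G[R]$.*

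*Proof.* Set
$$\ell=(h+8)\alpha+6,\quad n=\omega(5\ell),\quad r=(n(n+1))^4,\quad m=10g(r),\quad q=2hm.$$
Suppose $q$ disjoint paths, which we call *wires*, join terminals to a cell $z$. By Lemma 5, we may order the cells so that they strictly increase along every wire. Keep only the terminals of the wires, and delete the cells that meet no wire. Then $z$ is the last cell.

Passing to a minor, assume that $G$ consists of $G[R]$, an actual $q\times q$ grid $L$, and one edge $t_a\nu_a$ for each wire $a$. Here $t_a$ is the terminal of $a$, and $\nu_a$ lies on the top row $N$ of $L$.

We will build a wall from $L$, initial parts of wires, and a second grid. We then find a cross at a place where two wires first share a cell.

**Step 1: stems.** Let $y_a$ be the first cell of wire $a$ that meets another wire. The *stem* $S_a$ is the union of the earlier cells of $a$. It contains $t_a$ and is connected. Every vertex of $y_a$ has a neighbor in $S_a$, and distinct stems are disjoint.

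Fewer than $h$ wires have the same cell $y_a$, since otherwise their stems and that cell give a $K_{h,h}$ minor. So we can choose $2m$ wires with distinct cells $y_a$. Let $\Theta$ be the $m$ of them with the earliest $y_a$, and let $\Pi$ be the other $m$. Put $\tau=\max_{a\in\Theta}y_a$.

Let $F$ be the union of all cells after $\tau$ and all stems of wires in $\Pi$. It is invariant and contains every wire of $\Pi$. By Lemma 8(b), the terminals of $\Pi$ are $2$-linked in $G[F]$.

**Step 2: a second grid.** Form a digraph on $R$ as follows. Include all edges of $G[F]$ in both directions. Whenever a wire of $\Theta$ steps from a cell $y\le\tau$ to a cell $y'$, include all edges directed from $y$ to $y'$.

Pair $\Theta$ with $\Pi$. For each pair, follow the random lift of the first wire to $z$, and then a random lift of the second wire backwards to its terminal. These are walks in the digraph. As in (R), they together visit each vertex at most once in expectation. By Menger's theorem, there are $m$ disjoint directed paths from the terminals of $\Theta$ to those of $\Pi$.

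The path starting at $t_a$ consists of a part $c_a$ outside $F$, followed by a part in $F$ with first vertex $f_a$. Outside $F$, a stem can be entered only from within itself. Therefore:

> **(1)** Cells strictly increase along $c_a$. Its vertices in cells before $y_a$ lie in $S_a$, and it meets no other stem.

By Lemma 8(a), the vertices $f_a$ form a $3$-linked set in $G[F]$. So they root an $r\times r$ grid model in $G[F]$.

Apply the Erdős–Szekeres theorem twice, reversing $N$ if necessary. We select $n(n+1)$ wires of $\Theta$ such that, in their order along $N$, the cells $y_a$ strictly increase and the vertices $f_a$ lie in distinct top branch sets in monotone order.

**Step 3: a wall.** Split the selected paths $c_a$ into $n+1$ consecutive bundles of $n$. For $j=1,\dots,n$, join bundle $j$ to bundle $j+1$ by $n$ nested U-shaped routes. Use $L$ for odd $j$ and the second grid for even $j$. The $i$th route from the inside runs along grid row $i+1$.

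The two innermost grid columns used for $j$ cross all $n$ routes and provide rungs between consecutive routes. Keeping alternate rungs gives an $n$-wall $W$. Its columns lie alternately in $L-N$ and in $F$. It meets $N$ only in vertices $\nu_a$ of selected wires.

Apply Lemma 10 to obtain $A$, $D$ and $W'$, with $5\ell$ consecutive rows and columns. Fix consecutive columns $\kappa\subseteq L$ and $\kappa'\subseteq F$ among them. Between these columns, each row consists of a path in $L$ ending at some $\nu_a$, the path $c_a$, and a path in $F$. By reflecting the drawing, assume that $\kappa$ is left of $\kappa'$ and that the cells $y_a$ increase from top to bottom.

**Step 4: choosing a window.** Divide the rows into $\ell$ *windows* of five consecutive rows. Within a window, number the rows and their wires $1,\dots,5$. Between $\kappa$ and $\kappa'$, let $O$ be the box formed by rows $2$ and $4$, and let $O^+$ be the box formed by rows $1$ and $5$. Put $K=K(O)$ and $K^+=K(O^+)$. Then
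$$O\subseteq L\cup c_2\cup c_4\cup F,\qquad K\cup c_2\cup c_4\subseteq K^+.$$
The sets $K^+$ of different windows are disjoint. Choose a window with the following properties.

- **(W1)** $A$ avoids the segment $N[\nu_1,\nu_5]$. The set $K^+$ contains no component of $N-A$ and no terminal $t_a$ with $\nu_a\in A$.
- **(W2)** $A$ avoids $S_a\cup y_a$ for every wire $a$, selected or not, with $\nu_a\in N[\nu_1,\nu_5]$. It also avoids all cells $y$ with $y_2\le y\le y_3$.
- **(W3)** $K^+$ contains less than a quarter of $z$.
- **(W4)** The random lifts of all wires together have fewer than $1/2$ steps between $A$ and $K^+$ in expectation.

These conditions exclude at most $3\alpha+1$, $(h+1)\alpha$, $4$ and $4\alpha$ windows, respectively. For (W2), the intervals $[y_2,y_3]$ of different windows are disjoint, and each vertex lies in $S_a\cup y_a$ for fewer than $h$ wires. For (W4), property (R) gives at most $2\alpha$ expected steps incident with $A$. The total is less than $\ell$, so a suitable window exists.

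Call a wire $a$ *inner* if $\nu_a$ lies strictly between $\nu_2$ and $\nu_4$ on $N$. That open segment avoids $A\cup O$ and contains $\nu_3$, so it lies in $K$. Conversely:

> **(2)** If $t_a\in K$, then $a$ is inner.

Indeed, $\nu_a\notin A$ by (W1). Also $\nu_a\notin O$, because $t_2,t_4\in O$. So the component of $N-A-\{\nu_2,\nu_4\}$ containing $\nu_a$ lies in $K$. By (W1), it is not a component of $N-A$. By Lemma 11, it contains neither $\nu_1$ nor $\nu_5$. It must be the open segment.

**Step 5: two ways into a cell.** Let $a$ be an inner wire for which $y:=y_a$ is earliest. Then $y\le y_3<y_4\le\tau$. The stem $S_a$ avoids $A$, $L$, $F$, $c_2$ and $c_4$, and it is adjacent to $\nu_a\in K$. Hence $S_a\subseteq K$.

Every vertex of $y$ has a neighbor in $S_a$, and $y$ avoids $A$, $L$, $F$ and $c_4$. Therefore $y\subseteq K\cup c_2\subseteq K^+$.

Let $b\ne a$ be another wire meeting $y$. We claim:

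> **(3)** There is a connected set $J\subseteq K^+\setminus S_a$, lying in cells before $y$, such that every vertex of $y$ has a neighbor in $J$, and $J$ contains a terminal attached to $N[\nu_2,\nu_4]$.

If $b$ is inner, then $y_b=y$ by the choice of $a$, and $J=S_b$ works.

Suppose $b$ is not inner. By (2), $t_b\notin K$. By (W4), some lift of $b$ has no step between $A$ and $K^+$. Follow it backwards from $y$ to the first vertex $v\notin K$, possibly its vertex in $y$. Then $v\in O$.

Since $y_b\le y<y_4\le\tau$, the wire $b$ is neither wire $4$ nor a member of $\Pi$. So $v\notin F$, and $v\notin c_4$ by (1). Thus $v\in c_2$.

Let $P$ be the increasing path of $Q$ that follows the cells of $c_2$ from $t_2$ to $v$, and then the cells of $b$ from $v$ to $y$. Every cell of $P$ either lies in $S_2$, or lies in the interval $[y_2,y]$ and belongs to no stem. If $v\notin S_2$, this follows from (1). If $v\in S_2$, then $b$ is wire $2$, and $P$ is an initial part of that wire.

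Consequently, all lifts of $P$ avoid $A$, $S_a$, $F$, $L$ and $c_4$. For each $x\in y$, take a lift of $P$ ending at $x$, and follow it backwards until it first meets $c_2$. Until then it stays in $K$. Let $J$ be the union of these subpaths minus $y$, together with the part of $c_2$ in cells before $y$. This proves (3).

**Step 6: two ways out.** Follow the random lifts of $a$ and $b$ forwards from $y$, stopping each when it leaves $K^+$. A lift fails to reach $O^+$ only if it ends in $z\cap K^+$ or steps from $K^+$ into $A$. By (W3) and (W4), the expected number that reach $O^+$ exceeds
$$2-\tfrac14-\tfrac14-\tfrac12=1.$$
By (R), no single vertex meets all these successful paths. Menger's theorem gives two disjoint paths $E,E'$ from $y$ to $O^+$. They use only cells $\ge y$, and they lie in $K^+$ except for their last vertices.

Both end on $O^+-L$, which is a path from $t_1$ to $t_5$. Name them so that $E$ ends nearer to $t_1$.

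**Step 7: the cross.** Name the sets $S_a,J$ as $J_1,J_2$ so that their terminals attach at $u_1,u_2\in N[\nu_2,\nu_4]$, with $u_1$ nearer to $\nu_2$. Each of these sets is adjacent to the first vertices of both $E$ and $E'$. Consider two routes.

- From $\mathrm{ne}$, follow the top side to $\kappa$, go down to row $1$, and follow $O^+$ through $t_1$ to the end of $E$. Continue through $E$ and $J_2$ to $u_2$, and along $N$ to $\nu_4$. Follow row $4$ to the left side, and go down to $\mathrm{sw}$.
- From $\mathrm{se}$, follow the bottom side to $\kappa$, go up to row $5$, and follow $O^+$ through $t_5$ to the end of $E'$. Continue through $E'$ and $J_1$ to $u_1$, and along $N$ to $\nu_2$. Follow row $2$ to the left side, and go up to $\mathrm{nw}$.

The sets $J_1,J_2,E,E'$ are pairwise disjoint. Apart from the last vertices of $E$ and $E'$, they lie in $K^+\setminus L$. All other parts of the routes lie in $L$, on $O^+$, or in $W'$ outside $O^+$. By Lemma 11, the two routes are disjoint and lie in the compass. They form a cross, which is a contradiction. ∎

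## 6. Proof of Theorem 2

Let $q$ be as in Proposition 13, and set
$$w=4g(h^6),\qquad m=2wq+\alpha+1,\qquad r=6m+20,\qquad n=\omega\big((\alpha+1)(r+1)\big),$$
$$k_1=10q\,g(2nh^6),\qquad k=10g(k_1),\qquad s=3(hk+1)\,g(2k),\qquad p=3s.$$
All these numbers are polynomially bounded in $h$.

Suppose, for a contradiction, that $G-\operatorname{cl}(Y)$ has a heavy component whenever $|Y|\le p$. Then $G-Z$ also has a heavy component $\beta(Z)$ whenever $|Z|\le p$.

Apply Lemma 9 with $C=T=V(G)$. We obtain a $1$-linked set $S$ of size $s$ such that, whenever $|Z|\le s$, at most $|Z|$ vertices of $S$ lie outside $\beta(Z)$.

### Step 1: a first frame

We find disjoint $\pi_S$-invariant sets $L,R$ and a matching $l_1t_1,\dots,l_kt_k$ from $L$ to $R$ such that:

- $\{l_1,\dots,l_k\}$ is $3$-linked in $G[L]$;
- $T=\{t_1,\dots,t_k\}$ is $3$-linked in $G[R]$;
- $T$ is joined to $S$ by $k$ disjoint paths.

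Apply Theorem A to $S$ in $G/\pi_S$, with grid size $2k$.

*Case 1: there is an $S$-rooted grid model.* Let $L$ be the union of its first $k$ columns, and let $R$ be the union of the other $k$. For $i\le k$, choose an edge $l_it_i$ between the branch sets $(i,k)$ and $(i,k+1)$. Choose one root from $S$ in each top branch set.

In either half of the grid, any two equally large sets of top positions are joined by disjoint paths. By Lemma 4(a), the left roots are $1$-linked in $G[L]$, and the right roots are $1$-linked in $G[R]$. Nested routes, each running along a row and then up a column, link the $l_i$ to the left roots and the $t_i$ to the right roots. These routes are connected in $G$ because they contain roots. Lemma 8(a) gives the required linkedness.

*Case 2: there is a separation of order at most $g(2k)$ with at least $s/3$ vertices of $S$ on each side.* Choose $hk\,g(2k)$ vertices of $S$ strictly on each side. Since $S$ is $1$-linked in $G$, these two sets are joined by that many disjoint paths. By Lemma 5, we may assume that cells increase along the paths.

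Some separator cell $z$ meets at least $hk$ of the paths. By Lemma 6, $k$ of those also meet a common cell $z'<z$. Let $L$ be the union of the cells before $z$, and let $R$ be the union of the remaining cells. On each of these $k$ paths, let $t_i$ be the vertex in $z$ and let $l_i$ be its predecessor.

By Lemma 8(b), the first vertices of the paths are $2$-linked in $G[L]$, using $z'$. Their last vertices are $2$-linked in $G[R]$, using $z$. Lemma 8(a) again gives the required linkedness.

In both cases, put $Y_1=S\cup T$. By Theorem A, the $l_i$ root a $k_1\times k_1$ grid model in $G[L]$. Together with $R$ and $\pi_{Y_1}|_R$, this is a frame whose terminal set $T_1\subseteq T$ has size $k_1$.

### Step 2: an invariant grid

Let $Q$ be the quotient of this frame. We claim that $T_1$ is $3q$-linked in $Q$.

Consider a separation of $Q$ of order $j$. By Proposition 13 and Menger's theorem, at most $jq$ vertices meet all paths in $G[R]$ from $T_1$ to the separator cells. These vertices separate the terminals on one side from those on the other. Since $T_1$ is $3$-linked in $G[R]$, one side has at most $3jq$ terminals, as claimed.

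By Theorem A, $Q$ has a $T_1$-rooted square grid model of side $2nh^6$. Divide it into blocks of size $h^6\times h^6$. Every block contains a fixed vertex. Top blocks contain roots. For any other block, use Proposition 12, with the columns above it as the paths from the terminals.

By Lemma 4(a), the unions of the blocks form a grid model in $G$ itself. Take an $n$-wall $W$ in its top $n$ rows, and merge its columns in pairs. We obtain an $n\times n$ grid model $(B_{ij})$ in $G$ such that:

- each $B_{ij}$ is $\pi_{Y_1}$-invariant and contains a fixed vertex;
- each $B_{1j}$ meets $T$;
- row $i$ and column $j$ of $W$ run through row $i$ and column $j$ of the model, respectively.

Moreover:

> **(4)** If $|Z|<n/3$, every column of the model that avoids $Z$ lies in $\beta(Z)$.

Indeed, $T$ is joined to $S$ by disjoint paths, so at most $2|Z|$ vertices of $T$ lie outside $\beta(Z)$. Hence some column avoiding $Z$ meets $\beta(Z)$. A row avoiding $Z$ joins it to all other such columns.

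### Step 3: part of the grid avoids the heavy component

Apply Lemma 10 to $W$, obtaining $A$, $D$ and $W'$. Since $A$ meets at most $\alpha$ branch sets, the rows and columns of $W'$ include an $r\times r$ square of consecutive positions whose branch sets avoid $A$. All squares below lie within this one.

Put $Y=Y_1\cup A$, and let $C$ be the heavy component of $G-\operatorname{cl}(Y)$. From now on, cells and invariance refer to $\pi_Y$.

For a square $\Sigma$ of positions, its *ring* is the union of its boundary branch sets. Let $K_\Sigma$ be the component of $G-A$ minus the ring that contains the interior branch sets. By Lemma 4(a), $K_\Sigma$ is invariant.

The ring contains a box $O$, and $K_\Sigma\subseteq K(O)$. By Lemma 11, $K_\Sigma$ avoids the branch sets of the $r\times r$ square that lie outside $\Sigma$. Also, disjoint squares have disjoint sets $K_\Sigma$.

> **(5)** If $C$ meets the central branch set of a $5\times5$ square $\Sigma$, then $C\subseteq K_\Sigma$.

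To prove this, number the rows and columns of $\Sigma$ from $-2$ to $2$. Suppose (5) fails. Since $C$ avoids $A$, it contains a path from $B_{00}$ to the ring with all other vertices in $K_\Sigma$. By symmetry, assume that the path ends in a branch set $B^\uparrow$ of row $-2$. Put $B^\downarrow=B_{00}\cup B_{10}\cup B_{20}$.

By invariance, the quotient has a path $P$ from a cell in $B^\downarrow$ to a cell in $B^\uparrow$ whose inner cells are not singletons and lie in $K_\Sigma\setminus B^\downarrow$. Let $P'$ be a path in the quotient from $B_{-1,-2}$ to $B_{-1,2}$ within row $-1$ of $\Sigma$.

If $P$ and $P'$ are disjoint, lift both. Otherwise let $y,y'$ be the first and last cells of $P'$ on $P$. By Lemma 4(b), the subpath of $P$ between them has two disjoint lifts. Extend one along the rest of $P$. Extend the other along the initial and final parts of $P'$.

In either case, we get two disjoint connected sets within $K_\Sigma$ and the ring. One contains $B^\uparrow\cup B_{20}$, and the other contains $B_{-1,-2}\cup B_{-1,2}$. Extend the first along columns of $W'$ to the top and bottom sides of $D$. Extend the second along row $-1$ to the left and right sides. Continuing all four ends clockwise along $D$ to the next corner gives a cross. This proves (5).

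Now choose two squares of side $3m+1$, at distance at least $3$ from each other and from the border of the $r\times r$ square. Suppose $C$ meets both of their sets $K_\Sigma$. Then it meets the ring of the first square. By (5), it is contained in $K_{\Sigma'}$ for a $5\times5$ square $\Sigma'$ disjoint from the second square, which is impossible. So one of the two squares, call it $\Sigma$, satisfies
$$C\cap K_\Sigma=\emptyset.$$

### Step 4: a second frame

The square $\Sigma$ consists of $m$ concentric rings around a central square of side $m+1$. Contract the first $m$ branch sets in the top row of the central square to single vertices. Call the set of these vertices $T^*$, and call the resulting minor $G^*$.

Use the $m\times m$ grid model below $T^*$ as the outer grid. Let $R^*$ be the rest of $G^*$, with the partition induced by $\pi_Y$. All branch sets are connected and invariant, so this is a frame. Let $Q^*$ be its quotient.

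> **(6)** If $Z\subseteq R^*$ and $|Z|\le 2wq$, then $G[C]-Z$ has a heavy component, and this component is joined to $T^*$ in $G^*[R^*]-Z$.

Put $Z_0=Z\setminus T^*$. Since $|Y\cup Z_0|\le p$, the graph $G-\operatorname{cl}(Y\cup Z_0)$ has a heavy component. It lies in a heavy component $C'$ of $G[C]-Z_0$, and $C'\subseteq\beta(Z_0\cup A)$.

We have $|Z|+\alpha<m<n/3$. So there is a terminal $t\in T^*\setminus Z$ whose whole column in the model $(B_{ij})$ avoids $Z_0\cup A$. One of the $m$ concentric rings also avoids $Z_0\cup A$. By (4), this column and this ring lie in $\beta(Z_0\cup A)$.

Take a path in $\beta(Z_0\cup A)$ from $C'$ to the ring, stopping at its first vertex on the ring. Let $\Sigma'$ be the square bounded by the ring. The path starts outside $K_{\Sigma'}\subseteq K_\Sigma$, so it avoids $K_{\Sigma'}$ and hence the central square. Continue along the ring and down the column to $t$. This proves (6).

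Give each cell the total weight of its vertices, and let $\mathcal C$ be the set of cells meeting $C$. No cell of $\mathcal C$ is a singleton.

Let $\mathcal Z$ be any set of at most $2w$ cells of $Q^*$. By Proposition 13 and Menger's theorem, a set $Z$ of at most $2wq$ vertices meets all paths in $G^*[R^*]$ from $T^*$ to these cells. The heavy component and the path given by (6) therefore avoid every cell of $\mathcal Z$. Hence $Q^*[\mathcal C]-\mathcal Z$ has a heavy component that is joined to $T^*$ in $Q^*-\mathcal Z$.

So Lemma 9 applies in $Q^*$. It gives $\mathcal X\subseteq\mathcal B\subseteq\mathcal C$ such that $|\mathcal X|=w$ and $\mathcal X$ is $1$-linked in $Q^*[\mathcal B]$. It also gives $w$ disjoint paths from $T^*$ to $\mathcal X$ that meet $\mathcal B$ only in their last cells.

Since $w>3g(h^6)$, Theorem A gives an $\mathcal X$-rooted $h^6\times h^6$ grid model in $Q^*[\mathcal B]$. This model has no fixed vertices. Its top branch sets are joined to terminals by disjoint paths that otherwise avoid it. This contradicts Proposition 12, and completes the proofs of Theorems 2 and 1. ∎

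## 7. Open questions

The best exponent in Theorem 1 remains open, and I know no lower bound beyond $\Omega(h^2)$. Also, Corollary 3(1) bounds the number of individualizations but not the number of refinement rounds. It would be interesting to know whether a bounded dimension and $O(\log n)$ rounds suffice for every fixed $h$.

## References

1. J.-Y. Cai, M. Fürer, N. Immerman. An optimal lower bound on the number of variables for graph identification. *Combinatorica* 12 (1992).
2. C. Chekuri, J. Chuzhoy. Polynomial bounds for the grid-minor theorem. *J. ACM* 63 (2016).
3. J. Chuzhoy, Z. Tan. Towards tight(er) bounds for the excluded grid theorem. *J. Combin. Theory B* 146 (2021).
4. Z. Dvořák. On recognizing graphs by numbers of homomorphisms. *J. Graph Theory* 64 (2010). See also H. Dell, M. Grohe, G. Rattan, Lovász meets Weisfeiler and Leman, ICALP 2018.
5. R. Diestel, T. R. Jensen, K. Yu. Gorbunov, C. Thomassen. Highly connected sets and the excluded grid theorem. *J. Combin. Theory B* 75 (1999).
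6. A. García, P. Montealegre, M. Ríos-Wilson, J. Valenzuela. The Weisfeiler–Leman dimension of planar graphs is two. arXiv:2612.02788.
7. M. Grohe. Fixed-point definability and polynomial time on graphs with excluded minors. *J. ACM* 59 (2012). Full account: *Descriptive Complexity, Canonisation, and Definable Graph Structure Theory*, Cambridge University Press, 2017.
8. M. Grohe, S. Kiefer. A linear upper bound on the Weisfeiler–Leman dimension of graphs of bounded genus. ICALP 2019.
9. M. Grohe, D. Neuen, D. Wiebking. Isomorphism testing for graphs excluding small minors. *SIAM J. Comput.* 52 (2023).
10. L. Hella. Logical hierarchies in PTIME. *Inform. and Comput.* 129 (1996).
11. J. Hodor, H. La, P. Micek, C. Rambaud. Quickly excluding an apex-forest. arXiv:2404.17306.
12. N. Immerman, E. Lander. Describing graphs: a first-order approach to graph canonization. In *Complexity Theory Retrospective*, Springer, 1990.
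13. K. Kawarabayashi, R. Thomas, P. Wollan. A new proof of the flat wall theorem. *J. Combin. Theory B* 129 (2018); arXiv:1207.6927.
14. S. Kiefer, D. Neuen. The power of the Weisfeiler–Leman algorithm to decompose graphs. *SIAM J. Discrete Math.* 36 (2022).
15. S. Kiefer, D. Neuen. Bounding the Weisfeiler–Leman dimension via a depth analysis of I/R-trees. arXiv:2402.03274.
16. S. Kiefer, I. Ponomarenko, P. Schweitzer. The Weisfeiler–Leman dimension of planar graphs is at most 3. *J. ACM* 66 (2019).
17. D. Marx, P. Seymour, P. Wollan. Rooted grid minors. *J. Combin. Theory B* 122 (2017).
18. N. Robertson, P. Seymour. Graph minors XIII: The disjoint paths problem. *J. Combin. Theory B* 63 (1995).
19. T. Schneider, P. Schweitzer. An upper bound on the Weisfeiler–Leman dimension. arXiv:2403.12581.
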